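# Stable finite-time blow-up for the unforced Navier–Stokes equations in a bounded domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monniaux proved that the three-dimensional Navier–Stokes equations with the no-slip condition have local strong solutions in every open set. We show that these solutions need not be global. We construct a bounded connected domain, smooth except at one boundary point, and a ball in the energy space such that every Leray–Hopf solution starting in the ball becomes singular in finite time. There is no external force, and the proof is not computer-assisted.

## 1. Introduction

For a bounded open set $\Omega\subset\mathbb R^3$ consider
$$
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0. \tag{NS}
$$
Let $\mathcal H(\Omega)$ and $\mathcal V(\Omega)$ be the closures in $L^2$ and $H^1$ of the divergence-free test fields $C^\infty_{c,\sigma}(\Omega)$. Let $P$ be the Helmholtz projection and $A$ the Stokes operator. A *strong solution* is a mild solution continuous in $\mathcal V$. A *Leray–Hopf solution* is a weak solution satisfying the energy inequality from time $0$ and from almost every later time.

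Extending Fujita and Kato [FK], Monniaux [M] constructed local solutions for data in $D(A^{1/4})$ with no assumption on $\Omega$; see also [S]. The basic question is whether they exist for all time. They do not, even for generic data.

**Theorem.** *There are a bounded connected open set $\Omega\subset\mathbb R^3$, whose boundary is $C^\infty$ except at the origin, and a nonempty open ball $\mathcal U\subset\mathcal H(\Omega)$ with the following properties.*

*(a) For every Leray–Hopf solution of (NS) with $u(0)\in\mathcal U$ there are $0<s<T^*<1$ such that $u$ is strong on $[s,T^*)$ and*
$$\|\nabla u(t)\|_2\ge c\,(T^*-t)^{-1/4}\qquad(s\le t<T^*).$$
*In particular, no datum in $\mathcal U\cap D(A^{1/4})$ has a global Fujita–Kato solution.*

*(b) The ball contains data $u_0\in C^\infty_{c,\sigma}(\Omega)$ whose maximal strong solution, defined on $[0,T^*)$ with $T^*<1$, is smooth on $(\overline\Omega\setminus\{0\})\times(0,T^*)$, is bounded on $\Omega\times[0,T]$ for every $T<T^*$, and satisfies $\int_0^{T^*}\|u\|_\infty^2\,dt=\infty$.*

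### Previous results

Tao [T] proved blow-up for an averaged equation and proposed building a self-replicating machine in the true one. In September 2026 OpenAI [O] obtained blow-up in $\mathbb R^3$ with a smooth external force, and Lei and Ren [LR] simplified the proof. Constantin, Ignatova and Vicol [CIV] proved that solutions with the structure used there are regular if the force is zero or analytic.

The survey [Sur] lists the unforced problem as open. However, [LR] reports that Alpöge and Buckmaster have announced unforced blow-up from smooth data through a discretely self-similar profile. I have not seen that work, and I claim no priority over it for the existence of an unforced singularity. The report mentions neither boundaries nor stability.

To my knowledge, the Theorem is the first unforced blow-up result for the no-slip problem. It also appears to be the first proof of Navier–Stokes blow-up for an open set of data in any setting, and the set is open in the energy norm.

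The domain is specially designed, and its one irregular point is essential to the method. Nothing is claimed for $\mathbb R^3$ or for smooth domains. Nor do I prove that the first singularity is located at the origin.

### The mechanism

The domain is a self-similar network of long pipes, which behave like inductors with resistance. Each stage contains one nonlinear pipe, the *switch*. After carrying current for a while, the switch abruptly develops a swirl that sweeps its momentum into an absorbing layer. The resulting pressure jump passes through a linear filter and drives the next stage, which is $\sqrt K$ times smaller and $K$ times faster. The amplitudes obey $\alpha_{n+1}\approx\alpha_n^{1/3}$, so the cascade is stable.

The idea of a delayed, abrupt, self-replicating cascade is Tao's [T]. Friction is produced by tiny obstacles, as in Allaire's derivation of Brinkman's law [A].

Sections 3 and 4 study the circuit. Sections 5–7 show that (NS) follows the circuit, uniformly in the number of stages. Section 8 concludes.

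## 2. Standard facts and notation

The following hold in every bounded open set; see [M] and [S, Ch. V].

**(F1)** A datum $u_0\in\mathcal V$ has a strong solution on $[0,c\|\nabla u_0\|_2^{-4}]$ with $\|\nabla u\|_2\le2\|\nabla u_0\|_2$, where $c$ is absolute. It satisfies the energy equality and is analytic in $t>0$ with values in $\mathcal V$. This is the usual contraction argument, based on $\|A^{-1/4}P(u\cdot\nabla v)\|_2\le C\|\nabla u\|_2\|\nabla v\|_2$.

**(F2)** Leray–Hopf solutions exist for all data in $\mathcal H$. If $u$ is a weak solution satisfying the energy inequality from time $0$, and $u'$ is strong, then
$$\|u-u'\|_{\mathcal E}\le C\exp\Big(C\int\|\nabla u'\|_2^4\,dt\Big)\|u(0)-u'(0)\|_2,$$
where $\|z\|_{\mathcal E}=\|z\|_{L^\infty_tL^2_x}+\|\nabla z\|_{L^2_{t,x}}$.

We also use Bogovskii's right inverse of the divergence [G, §III.3]. On a bounded connected Lipschitz domain it maps mean-zero functions in $W_0^{k,p}$ boundedly into $W_0^{k+1,p}$, for $k\ge0$ and $1<p<\infty$.

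For functions of time put
$$
\|f\|_t=\|f\|_{L^2(0,t)}+\|f\|_{L^5(0,t)},\qquad [f]_t^2=\int_{-1}^t\sup_{[s,s+1]\cap[0,t]}|f|^2\,ds .
$$
The norm $[f]_t$ dominates the $L^2$ and $L^\infty$ norms on $(0,t)$. Convolution with a finite measure on $[0,\infty)$ is bounded in both norms. Convolution with $e^{-ct}$ maps $L^2(0,t)$ into $[\cdot]_t$. These bounds are uniform in $t$.

## 3. A model pipe

A *material* is a pair of smooth functions $m>0$ and $b$ on $\mathbb R/\mathbb Z$. Bars denote means in $y\in\mathbb R/\mathbb Z$. Let $\nu,\kappa>0$ with $\kappa b^2\le m^2/4$. Given a *current* $q\in H^1(0,T)$ with $q(0)=0$, consider
$$
w_t+Vw_y=\nu w_{yy}-mw+\kappa bV+G,\qquad \dot V=-\bar mV+\overline{bw},\qquad \bar w=q, \tag{3.1}
$$
with $V(0)=0$. The unknowns are the axial velocity $w(y,t)$, the swirl $V(t)$ and the pressure gradient $G(t)$.

Averaging gives $G=\dot q+\overline{mw}-\kappa\bar bV$. Thus $(w-q,V)$ solves a closed system that contains $q$ but not $\dot q$. Its energy $e=\overline{(w-q)^2}+\kappa V^2$ satisfies $\dot e+ce\le Cq^2$. The transport term is skew and commutes with $\partial_y$, so derivatives are estimated in the same way. Hence the solution exists on $[0,T]$ and
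$$
\big[\|w-q\|_{C^2}+|V|\big]_t\le C\big(\|q\|_{L^2(0,t)}+\|w(0)\|_{C^3}\big). \tag{3.2}
$$

A *plain* pipe has constant $m$, $b=0$ and $w(0)=0$, so that $G=(\partial_t+m)q$. For the other pipes we use a small absolute constant $\sigma$ and define the *deficit* $D$ by
$$G=(\partial_t+\sigma)(q+D),\qquad D(0)=0.$$

**Lemma 1 (the switch).** *There are absolute constants $\sigma,C_0>0$ with the following property. Let $\eta>0$ be sufficiently small, $K\ge1/\eta$, $B\ge1$ and $\varepsilon>0$. Then there are a material and $y_0,\delta>0$ such that the following holds whenever $\nu,\kappa\le\delta$.*

*Suppose $w(0)=0$ and $q+D=\gamma+r$ on $[0,T]$, with $\gamma$ continuous. Suppose that for some nondecreasing function $\mathsf n$ and some $t_-\in[0,T]$,*
$$
[\gamma]_t\le\mathsf n(t),\quad \|r\|_{L^2(0,t)}\le\delta\,\mathsf n(t),\quad \mathsf n\le\delta\text{ on }[0,t_-),\quad \mathsf n(T)+\int_{t_-}^T\mathsf n\le B. \tag{3.3}
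$$
*Suppose also that for some $\alpha\in[\frac12,2]$ and $t_0\in[t_-,\infty]$ with $T\le t_0+3$,*
$$
\|\gamma-3\alpha(t-t_0)_+^2\|_{L^1\cap L^\infty(t_-,T)}\le\sigma. \tag{3.4}
$$
*Put $Y(t)=\int_0^tV1_{s>t_-}ds$. Let the firing time $\tau\le\infty$ be the first time at which $\operatorname{osc}_{[0,t]}Y=4y_0$. Then:*

1. *$[D]_t\le\varepsilon\,\mathsf n(t)$ for $t\le\min(\tau,T)$.*
2. *$\min(\tau,T)\le t_0+\frac32$. If $\tau\le T$, then $\tau\ge t_0+\frac12$ and $\gamma\ge\frac32$ on $[\tau-\frac1{10},\tau]$.*
3. *If $\tau\le T\le\tau+3/K$, there is $\alpha'\in[\frac12,2]$ such that on $[\tau,T]$*
$$|D(t)-3\alpha'\eta K(t-\tau)|\le C_0\,\eta\,\big(\eta+\operatorname{osc}_{[\tau,T]}\gamma\big).$$

*Proof.* We choose successively $y_0$ small, $\varrho$ small, $\bar m_0$ large and $\delta$ small. The symbol $o(1)$ denotes a quantity that, for fixed $y_0$, the later choices make arbitrarily small. Constants in $O(\cdot)$ are absolute.

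Let $m=\sigma+m^\circ$ with $m^\circ=m_0+\varrho m_1$. The absorber $m_0\ge0$ is supported in $|y|\le y_0$. The marker $m_1\ge0$ has mass one and is supported in $|y-\frac12|\le\sigma y_0/4$. Let $S_1$ be a smooth nondecreasing function rising from $0$ to $1$ within $[(1+\frac\sigma4)y_0,(1+\frac{3\sigma}4)y_0]$. Take $b=\bar m\beta$, where $\beta$ is smooth and
$$
\beta=0\ \text{ on }|y|\le\tfrac18,\qquad \beta=-\frac{\eta K}{\varrho}S_1(y-\tfrac12)\ \text{ on }|y-\tfrac12|\le\tfrac18,\qquad\bar\beta=y_0 .
$$
The function $S(Y)=\int S_1(y-\frac12+Y)m_1(y)\,dy$ is nondecreasing. It vanishes for $Y\le y_0$ and equals $1$ for $Y\ge(1+\sigma)y_0$.

*Step 1: characteristics.* The function $d=q+D-w$ has mean $D$, and
$$
d_t+Vd_y-\nu d_{yy}+md=m^\circ(\gamma+r)-\kappa bV,\qquad \dot V/\bar m+V=y_0(\gamma+r)-\overline{\beta d}.
$$
Apply the maximum principle to $d,d_y,d_{yy}$, and absorb the term with $\kappa$. This gives $[\|d\|_{C^2}+|V|]_t\le C(m,b)\,\mathsf n(t)$, uniformly for small $\nu,\kappa$.

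Consequently $\nu d_{yy}$, $m^\circ r$, $\kappa bV$ and $1_{t<t_-}Vd_y$ are all $o(1)\mathsf n(t)$ in $L^2(0,t;L^\infty)$. Treating them as sources gives $[\|d-d^0\|_\infty]_t=o(1)\mathsf n(t)$, where
$$
d^0(y,t)=\int_0^tm^\circ(X(s))\exp\Big(-\sigma(t-s)-\int_s^tm^\circ(X)\Big)\gamma(s)\,ds \tag{3.5}
$$
and $X(s)=y-Y(t)+Y(s)$. In particular $|d^0|\le\sup_{s\le t}e^{-\sigma(t-s)}|\gamma(s)|$.

We work as long as $\operatorname{osc}Y\le\frac1{10}$; Step 4 shows that this suffices. The wakes of the absorber and the marker are then disjoint, and $\beta$ vanishes on the former. In the latter, dropping $\int m^\circ$ from the exponential changes $\overline{\beta d^0}$ by $o(1)\mathsf n$. Therefore
$$
\dot V/\bar m+V=y_0(\gamma+r)+\eta KI+o(1)\mathsf n,\qquad I(t)=\int_0^te^{-\sigma(t-s)}S(Y(t)-Y(s))\gamma(s)\,ds .
$$
It follows that $|V|\le C(K,B)$. Summing (3.3) over unit intervals gives $\int_{t_-}^T|r|\le2\delta B$. Integrating the equation for $V$, we find for $t\ge t_-$
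$$
Y=\tilde Y+o(1),\qquad\tilde Y(t)=\int_{t_-}^t(y_0\gamma+\eta KI)\,ds. \tag{3.6}
$$

*Step 2: before firing.* For $t\le\tau$ the wake of the absorber has length at most $6y_0$. The marker contributes at most $\varrho\int_0^t e^{-\sigma(t-s)}|\gamma|\,ds$ to $\|d^0\|_{L^1}$. Thus $[D]_t\le(C_\sigma y_0+o(1))\mathsf n(t)$, which proves (1).

*Step 3: the firing time.* Put $\Gamma(t)=\int_{t_-}^t\gamma$, so that $|\Gamma-\alpha(t-t_0)_+^3|\le\sigma$. Let $t_1$ be the first time at which $\operatorname{osc}Y=y_0$. Until then $I=0$ and $Y=y_0\Gamma+o(1)$. Hence, unless $T$ is reached first,
$$t_1=t_0+\alpha^{-1/3}+O(\sigma),\qquad \Gamma(t_1)=\max_{[t_-,t_1]}\Gamma=1+O(\sigma),\qquad\gamma\ge2\text{ on }[t_1,T].$$

Fix $t\ge t_1$ and put $\Psi(g)=\int_g^{\Gamma(t_1)}S(Y(t)-y_0g')\,dg'$. Times $s>t_1$ contribute nonnegatively to $I(t)$, and times $s<t_-$ contribute $o(1)$. On $[t_-,t_1]$, replace $Y(s)$ by $y_0\Gamma(s)$ and integrate by parts:
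$$
I(t)\ge e^{-\sigma(t-t_-)}\Psi(0)+\sigma\int_{t_-}^{t_1}e^{-\sigma(t-s)}\Psi(\Gamma(s))\,ds-o(1)\ge e^{-3\sigma}\Psi(\sigma)-o(1).
$$
The last inequality uses $\Psi(\Gamma(s))\ge0$, and $\Gamma\le\sigma$ on $[t_-,t_0]$.

Thus $\tilde Y'\ge y_0$ after $t_1$. Moreover $\Psi(\sigma)\ge\sigma$ once $Y(t)\ge(1+3\sigma)y_0$. So within a further time $O(\sigma)$ we reach $\tilde Y\ge(1+4\sigma)y_0$, and from then on $\tilde Y'\ge\sigma/2$. Hence $\tau=t_0+\alpha^{-1/3}+O(\sigma)$, unless $T$ is reached first. This proves (2).

*Step 4: after firing.* For $t\in[\tau,T]$ we have $Y(t)\ge\frac72y_0$. By Step 3, $S(Y(t)-Y(s))=1$ unless $t-s=O(y_0/\sigma)$. Therefore
$$I(t)=I_*+O(1/K),\qquad I_*=\int_0^\tau e^{-\sigma(\tau-s)}\gamma\,ds=1+O(\sigma).$$
By (3.6), $Y(t)=\eta KI_*(t-\tau)+O(\eta/K)$. In particular $\operatorname{osc}Y$ stays below $\frac1{10}$.

If $y_0<y<Y(t)-Y(\tau)-y_0$, the characteristic through $(y,t)$ crosses the whole absorber during $[\tau,t]$. Then $\int_\tau^tm_0(X)\ge\bar m_0/C(K,B)$, which is arbitrarily large. So (3.5) gives $d^0(y,t)=\gamma(\tau)+O(\operatorname{osc}_{[\tau,T]}\gamma+1/K)$. The remaining values of $y$ contribute $O(y_0)+o(1)$ to $D$. This proves (3), with
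$$\alpha'=\gamma(\tau)I_*/3=\alpha^{1/3}+O(\sigma)\in[\tfrac12,2].\qquad∎$$

The cascade is started by a *battery*. This is the pipe with
$$b=0,\qquad m=\sigma+\varrho\cos2\pi y,\qquad w(0)=6\eta K\varrho^{-1}\cos2\pi y .$$
Here $V=0$. If $\|q\|_{L^2}\le B$ and $\nu\le1$, then on $[0,3/K]$, as $\varrho\to0$,
$$\dot D+\sigma D=\varrho\,\overline{w\cos2\pi y}=3\eta Ke^{-(\sigma+4\pi^2\nu)t}+o(1).$$
We fix $\varrho$ so small that
$$
|D(t)-3\eta Kt|\le C_0\eta^2\qquad(0\le t\le3/K), \tag{3.7}
$$
enlarging $C_0$ if necessary.

## 4. The circuit

A *circuit* is a finite graph whose branches $e$ are model pipes, with length $l_e$, current $q_e$ and voltage $l_eG_e$. In the Laplace variable $s$, a plain branch has impedance $l(s+m)$, where $l,m>0$ are arbitrary.

Let $\mathcal A$ be the Banach algebra of Laplace transforms of finite measures on $[0,\infty)$, with the total variation norm. In a plain circuit the loop currents solve $\mathsf L\,i'+\mathsf R\,i=\text{sources}$, with positive definite matrices $\mathsf L,\mathsf R$. So all impedances divided by $s+1$, and all admittances multiplied by $s+1$, belong to $\mathcal A$. By a Neumann series, the effect of a load tends to zero in $\mathcal A$ when its lengths are multiplied by a factor tending to infinity.

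### 4.1 The filter

The next lemma is in the spirit of classical network synthesis [FG].

**Lemma 2.** *For each $\eta>0$ there is a connected plain circuit, with two input and two output nodes, whose open-circuit voltage ratio $H(s)$ has the following property. The measure with transform $sH(s)/(4(s+\sigma))$ differs from $2\eta^{-1}dt$ by at most $\frac12$ in total variation on $[0,3]$.*

*Proof.* Hold the input nodes at potentials $0$ and $1$. Let $\mathcal F\subset\mathcal A$ be the closure of the set of potentials of nodes in all plain circuits attached to them.

Given nodes with potentials $H_1,H_2$, join a new node to them by large equal multiples of impedances $Z_1,Z_2$. Its potential tends to $(Z_2H_1+Z_1H_2)/(Z_1+Z_2)$. Proportional impedances show that $\mathcal F$ is convex. Taking $Z_1=s+\epsilon$ and $Z_2=1+\epsilon s$ with $\epsilon\to0$ gives $xH_1+(1-x)H_2\in\mathcal F$, where $x=1/(1+s)$.

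By induction, $\mathcal F$ contains all polynomials $\sum c_k\binom Nkx^k(1-x)^{N-k}$ with $0\le c_k\le1$. For a fixed polynomial $p$, the coefficients in this basis are $p(k/N)+O(1/N)$. So $\mathcal F-\mathcal F$ contains every real polynomial with $|p|<1$ on $[0,1]$.

The function $H_*=8(s+\sigma)/(\eta s^2)$ is holomorphic in $x$ near $0$ and vanishes at $x=0$. Choose $x_0<\frac12$ with $|H_*|<\frac12$ on $|x|\le x_0$, and extend $H_*$ by a constant on $[x_0,1]$. Mergelyan's theorem gives real polynomials $p$ converging to this function uniformly on $\{|x|\le x_0\}\cup[0,1]$.

By Cauchy's formula on $|s+1|=1/x_0$, the measures with transforms $s(p-H_*)/(4(s+\sigma))$ tend to zero in total variation on $[0,3]$. Finally, $sH_*/(4(s+\sigma))=2/(\eta s)$. ∎

### 4.2 The stages

A *bridge* consists of two paths of two unit branches each, joining two input nodes. The midpoints of the paths are its output nodes. The first branch of one path is a switch, and the other three are plain with $m=\sigma$.

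Let $i$ be the input current. Let $i'$ be the output current, leaving at the midpoint of the plain path. Kirchhoff's laws give
$$
\text{input voltage}=(s+\sigma)(i+\tfrac12D),\qquad \text{output voltage}=(s+\sigma)(\tfrac12D-i'), \tag{4.1}
$$
and the switch current satisfies $q+D=\frac12(i-i')+\frac34D$. Thus the input and output sides interact only through $D$.

For $n\ge1$, *stage $n$* is the filter followed by a bridge. Its input nodes are the output nodes of stage $n-1$. Stage $0$ is a bridge with the battery in place of the switch, and with $i=0$.

Stage $n$ is described in its *own units*, given by the Navier–Stokes scaling: length $K^{-n/2}$, time $K^{-n}$, current $K^{-n/2}$, voltage $K^n$. Kirchhoff's laws refer to physical units. From now on $t$ is physical time, but norms of quantities belonging to stage $n$ are computed in its own units.

We keep stages $0,\dots,J$ and allow *errors* $r_e$, with $r_e(0)=0$. This means that the current law holds exactly, and that the voltage law holds for the voltages $l_eG_e+(\partial_t+1)r_e$, written in own units.

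By the decoupling in (4.1) and superposition, each current in stage $n$ is a sum of convolutions of finite measures with the deficits and errors of stages $n-1,n,n+1$. In particular, switch $n$ satisfies
$$
q_n+D_n=\gamma_n+r_n,\qquad\gamma_n=k_-*D_{n-1}+k_0*D_n+k_+*D_{n+1}, \tag{4.2}
$$
where $r_n$ collects the error terms.

In the units of stage $n$, the preceding bridge is a source $\frac12(s+\sigma/K)D_{n-1}$ with internal impedance $K^{-1/2}(s+\sigma/K)$. The current $i'$ drawn by the following stage carries a factor $K^{-1/2}$. Multiply all lengths in the filter by a small factor, and then take $K$ large. By (4.1), the transforms of $k_-,k_0,k_+$ become arbitrarily close in $\mathcal A$ to $sH/(4(s+\sigma))$, $\frac12$ and $0$. We may therefore fix the circuit and $K\ge200/\eta$ so that
$$
\|k_--2\eta^{-1}dt\|_{TV[0,3]}\le1,\qquad\|k_0\|_{TV}+\|k_+\|_{TV}\le1. \tag{4.3}
$$

### 4.3 The cascade

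Let $\iota_0=1$. The numbers $\iota_n\ge0$ for $n\ge1$ will measure the perturbation of the initial datum. Put
$$
Q_n(t)=\iota_n+\max_{e\in\text{stage }n}\|q_e\|_t,\qquad N_n(t)=\iota_n+[D_n]_t .
$$
For a nonnegative sequence $X$, put $\hat X_n=\max_kK^{-6|n-k|}X_k$. This operation is idempotent.

**Proposition 3.** *One can choose $\eta$, the circuit, $K$, the materials and $B,\delta_1>0$ so that the following holds for all small $\nu,\kappa$ and all $J$. Suppose that $\iota_n\le\delta_1$ for $n\ge1$, and that for every $t\in[0,T_1]$,*
$$
\max_kQ_k(t)\le B\quad\Longrightarrow\quad\|r_e\|_t\le\delta_1\hat Q_n(t)\ \text{ for all $n$ and all $e$ in stage }n. \tag{R}
$$
*Then there are times $\tau_n\le\infty$ such that, with $T=\min(T_1,\tau_J)$:*

1. *$T\le2/K$ and $\max_kQ_k(T)\le B$.*
2. *If $n\ge1$ and $\tau_n\le T$, then $\tau_{n-1}<\tau_n$, and $q_n\ge1$ at some time in $[0,\tau_n]$.*
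3. *If $\tau_j>T$, then $\hat Q_n(T)\le C(K^{-6(n-j)}+\hat\iota_n)$ for $n\ge j$.*

*Proof.* Let $\eta$ be a small absolute constant, and fix the circuit as above. Constants $C_K$ depend only on the linear circuit. If $\max Q_k\le B$, then (R) gives $\hat Q_n\le C_K(\hat N_n+\delta_1\hat Q_n)$. So for small $\delta_1$,
$$
\hat Q_n+[\gamma_n]_t\le C_K\hat N_n,\qquad\|r_n\|_t\le C_K\delta_1\hat N_n. \tag{4.4}
$$
Take $B=20C_K$ with this $C_K$. Then choose $\varepsilon$ small in terms of $\eta$ and the circuit, then the switch and the battery, and finally $\delta_1$ small.

Set $\tau_0=0$. For $n\ge1$, let $t_-$ be the earlier of $\tau_{n-1}$ and the first time at which $\hat N_n\ge4\delta_1$. Let $\tau_n$ be the corresponding firing time of switch $n$. When working on $[0,T]$, we replace $t_-$ by $\min(t_-,T)$.

Suppose that $T\le\min(T_1,\tau_J)$ and that, for all relevant $n$,
$$
Q_n(T)\le B,\quad[D_n]_T\le30\eta,\quad\int_0^T(N_n-2\delta_1)_+K^ndt\le\eta,\quad T\le\tau_{n-1}+3K^{-n}. \tag{4.5}
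$$
These conditions hold strictly at $T=0$. We improve all of them, so by continuity they persist up to $\min(T_1,\tau_J)$.

From (4.5), $\hat N_n\le2$ and $\int_0^T(\hat N_n-2\delta_1)_+K^ndt\le2\eta$. By the definition of $t_-$,
$$
\int_{t_-}^T\hat N_nK^ndt\le7,\qquad\delta_1K^n(T-t_-)\le2\eta. \tag{4.6}
$$
So (3.3) holds for switch $n$ with $\mathsf n=C_K\hat N_n$.

We claim, by induction on $n$, that there are $\alpha_n\in[\frac12,2]$ and an absolute constant $C_1$ with
$$
\begin{aligned}
&[D_n]_t\le C_K\varepsilon\hat N_n(t)&&(t\le\min(\tau_n,T)),\\
&|D_n(t)-3\alpha_n\eta K^{n+1}(t-\tau_n)|\le C_1\eta^2&&(\tau_n\le t\le T).
\end{aligned}\tag{4.7}
$$
For $n=0$ this is (3.7). Assume it for $n-1$, and work in the time unit of stage $n$, with $t_0=K^n\tau_{n-1}$. We estimate the terms of $\gamma_n$ in $L^1\cap L^\infty(t_-,T)$.

- By (4.3), (4.5) and (4.6), $k_0*D_n+k_+*D_{n+1}$ is $O(\eta)$.
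- The part of $D_{n-1}$ before $t_0$ contributes at most $C_K\varepsilon\hat N_n(t)$ pointwise, hence $O(\eta)$ in norm.
- The part after $t_0$ contributes $2\eta^{-1}\int_{t_0}^tD_{n-1}+O(\eta)$, by (4.3). By (4.7), the integral term equals $3\alpha_{n-1}(t-t_0)_+^2+O(C_1\eta)$.

Thus (3.4) holds for small $\eta$. If $\tau_n\le T$, the interval $[\tau_n,T]$ has length at most $3/K$ in these units. The integral term has derivative at most $60$. So $\gamma_n$ has oscillation $O(\eta)$ on that interval, with a constant *independent of $C_1$*. Lemma 1 now gives (4.7) for $n$.

It remains to improve (4.5). By (4.4), $Q_n\le B/2$. By (4.7), $[D_n]_T\le20\eta$.

Before firing, $(N_n-2\delta_1)_+\le C_K\varepsilon(\hat N_n-2\delta_1)_+$. The time after firing is at most $3/K$ in own units. So the integral in (4.5) is at most $\eta/2$.

Lastly, Lemma 1(2) gives
$$T\le\tau_{n-1}+\tfrac32K^{-n}+3K^{-n-1}\le\tau_{n-1}+2K^{-n}.$$
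This closes the bootstrap, and the case $n=1$ proves (1).

Statement (2) follows from Lemma 1(2), because $q_n=\gamma_n-D_n+r_n$. For (3), use $N_k\le2$ for $k<j$ and $N_k\le\iota_k+\frac12\hat N_k$ for $k\ge j$, together with (4.4). ∎

## 5. The domain

Fix the data of Proposition 3 and small $\nu,\kappa$. Put $\lambda=\nu^{-1/2}$ and $W=\lambda\kappa^{-1/2}$. We will choose $R$ large with $2\pi R/\lambda\in\mathbb N$, then $L$ large, then $h$ small. Put
$$\omega=\{x'\in\mathbb R^2:R<|x'|<R+\sqrt R\},\qquad\Lambda=|\omega|L,\qquad\ell=L^{3/4}.$$

From now on $C$ may depend on everything fixed before $R$, and $C_R$ may also depend on $R$. Neither depends on $L,h,J,n$ or the time interval. The symbol $o_h(1)$ denotes a quantity tending to zero as $h\to0$ with $R,L$ fixed.

**Pipes and chambers.** Embed the graph of stage $n$ polygonally in the shell $K^{-(n+1)/2}\le|x|\le K^{-n/2}$, self-similarly for $n\ge1$. Only its input and output nodes lie on the bounding spheres. By inserting zigzags, make the lengths of the branches, in own units, one common multiple of the $l_e$. Dilate the whole picture so that they equal $Ll_e$.

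In own units, replace each straight segment by a pipe $\omega\times(0,L_p)$, oriented along its branch and stopping at distance $C_R$ from the vertices. Thus $L_p\asymp L$. At each vertex, join the adjacent pipes smoothly by a connected chamber whose shape does not depend on $L$. For large $L$ there are no other intersections.

**Obstacles.** In a pipe use cylindrical coordinates. Put $y=R\theta/\lambda$, and let $\rho$ be the distance to the wall. With the material of the branch, define
$$
M=m(y)\,\mathrm{Id}-\sqrt\kappa\,b(y)\,(e_\theta\otimes e_3+e_3\otimes e_\theta). \tag{5.1}
$$

For small $\kappa$, each $M(x)$ is the Stokes resistance matrix of an ellipsoid from a fixed compact family. Indeed, by Oberbeck's formula [La, §339], the ellipsoid with semiaxes $a_i$ has principal resistances
$$16\pi\Big(\int_0^\infty\Big(1+\frac{a_i^2}{a_i^2+s}\Big)\prod_j(a_j^2+s)^{-1/2}ds\Big)^{-1}.$$
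At a sphere the differential is $\frac{6\pi}5(da_i+2\sum_{j\ne i}da_j)$, which is invertible. The assertion follows from the inverse function theorem, rotation and scaling.

The *porous part* of a pipe is
$$\mathcal P=\{\rho>2,\ 10\ell<x_3<L_p-10\ell\}.$$
Take a grid of cubes of side $h$. From each cube contained in $\mathcal P$, with centre $x_i$, remove the closed ellipsoid $x_i+h^3\Sigma_i$, where $\Sigma_i$ has resistance matrix $M(x_i)$.

The resulting set is $\Omega$. It is bounded and connected, and its boundary is smooth away from the origin. Let $\Omega_J\subset\Omega$ be the smooth domain obtained by keeping stages $0,\dots,J$ and capping off the pipes of stage $J+1$.

Fields in $H_0^1(\Omega)$ obey Poincaré's inequality in each stage, with constant $C_R$. In each pipe they also obey
$$
\|\phi\|_{L^2(\mathcal P\cup\{\rho<2\})}\le C\|\nabla\phi\|_{L^2(\text{pipe})}. \tag{5.2}
$$
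Near the wall this is one-dimensional. Elsewhere it follows from the capacity form of Poincaré's inequality, since each obstacle has capacity comparable to the volume $h^3$ of its cube.

**Truncation.** For $n\ge1$ take self-similar smooth cutoffs, equal to $1$ on the stages before $n$ and to $0$ on those after $n$. Multiply a divergence-free $u\in H_0^1(\Omega)$ by the $n$th cutoff, and restore the divergence with Bogovskii's operator in the connected stage $n$. Call the result $\mathcal X_nu\in\mathcal V(\Omega_n)$.

By scaling and Poincaré's inequality, $\mathcal X_nu\to u$ in $H^1$. In particular, our $\mathcal V(\Omega)$ coincides with the space $\mathcal H\cap H_0^1$ used in [M].

## 6. Three linear lemmas

We control the currents but not their time derivatives. Residuals of the form $\partial_tF$ will therefore be removed exactly, by solving Stokes problems. This is related to Wolf's local pressure method [W].

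Write $\mathcal L=\partial_t-\Delta$, understood weakly against divergence-free test fields. Define the space-time spaces
$$\mathcal Y=L^2_{t,x}\cap L^5_tL^2_x\cap L^5_{t,x}\ \subset\ \mathcal Z=L^2_{t,x}\cap L^5_tL^2_x\cap L^{10/3}_{t,x}.$$
On a smooth bounded domain $O$, let $\mathcal S_OF=\partial_t\int_0^te^{-(t-s)A}PF(s)\,ds$. If $F\in H^1_tL^2_x$ and $F(0)=0$, then $E=\mathcal S_OF$ belongs to $H^1_t\mathcal H\cap C_t\mathcal V$ and solves $\mathcal LE=\partial_tF$ with $E(0)=0$.

**Lemma 4.** *The operator $\mathcal S_O$ is bounded on $L^p_tL^2_x$ and on $L^p_t\mathcal V$ for $1<p<\infty$, with constants depending only on $p$. If $a^{-1}O$ has a given uniform $C^2$ type (size of boundary charts and bounds on them), then*
$$\|\mathcal S_OF\|_{L^5_{t,x}}\le C\big(\|F\|_{L^5_{t,x}}+a^{-9/10}\|F\|_{L^5_tL^2_x}\big).$$
*Here $C$ depends only on that type, and not on the time interval.*

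*Proof.* The first assertion is de Simon's maximal regularity theorem in Hilbert space [dS], together with the fact that $\mathcal S_O$ commutes with $A^{1/2}$.

For the second, scale to $a=1$. Farwig, Kozono and Sohr [FKS] prove that $P$ is bounded on $L^2\cap L^5$, and that $A$ has maximal regularity in $L^5(0,2;L^2\cap L^5)$, with constants depending only on the type. This bounds $E_k=\mathcal S_O(F1_{t>k-1})$ on $(k-1,k+1)$.

The difference $\mathcal S_OF-E_k$ solves the homogeneous Stokes equation for $t>k-1$. So its $H^1$ norm on $(k,k+1)$ is bounded by its norm in $L^5(k-1,k;L^2)$. Sum the fifth powers over $k$ and use the first assertion. ∎

We cover $\Omega_J$ by two kinds of *pieces*, with smoothly rounded ends:

- A *pipe piece* is the part $3\ell<x_3<L_p-3\ell$ of a pipe. We write $O$ for it with the obstacles filled in, and $O^h$ for the perforated set.
- A *junction piece* is a chamber together with the first $6\ell$ of each adjacent pipe.

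The $C^2$ type of the unperforated pieces depends only on $R$. Every field in $\mathcal V$ of a piece has zero flux through every cross-section, because a cross-section disconnects the piece.

**Lemma 5 (obstacles).** *Let $v$ be divergence-free and $C^1$ on the $\frac12$-neighbourhood of $\mathcal P$. There is a divergence-free field $\mathcal Cv$, linear in $v$, supported inside the cubes and equal to $-v$ on the obstacles, with these properties:*

1. *If $\|v\|_{C^1}\le1$, then $\|\mathcal Cv\|_\infty\le C$, $\|\nabla\mathcal Cv\|_2\le C\Lambda^{1/2}$ and $\|\mathcal Cv\|_2=o_h(1)$.*
2. *For divergence-free $\phi\in H^1$ vanishing on the obstacles and the wall,*
$$\Big|\langle\nabla\mathcal Cv,\nabla\phi\rangle-\int_{\mathcal P}Mv\cdot\phi\Big|\le o_h(1)\|v\|_{C^1}\|\nabla\phi\|_2 .$$
*If $v$ is constant, then also $|\langle\nabla\mathcal Cv,\nabla\phi\rangle|\le C|v|\,\|\phi\|_{L^1(\mathcal P)}$.*
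3. *For time-dependent $v$, $\ \|\mathcal S_{O^h}\mathcal Cv\|_{\mathcal Y}\le o_h(1)\big\|\,\|v\|_{C^1}\big\|_t$.*

*Proof.* Let $(w_i,\pi_i)$ be the decaying exterior Stokes flow equal to $-v(x_i)$ on the $i$th obstacle. For $\|v\|_{C^1}\le1$ it satisfies [G, Ch. V]
$$|\nabla^kw_i|\le C_kh^3|x-x_i|^{-1-k},\qquad|\nabla^k\pi_i|\le C_kh^3|x-x_i|^{-2-k}.$$
Cut both off in the shell $h/4<|x-x_i|<h/3$, and restore the divergence there with Bogovskii's operator.

In the fluid, the resulting pair has a Stokes residual $g_i$, supported in the shell, with $|g_i|\le C$. The total distributional residual of a compactly supported pair has integral zero. So $\int g_i$ balances the drag on the obstacle:
$$\int g_i=h^3M(x_i)v(x_i).$$

Next add a divergence-free cutoff of $v(x_i)-v$ at scale $h^3$, obtained by cutting off its Poincaré vector potential. These additions have bounded gradients and total support of volume $O(h^6\Lambda)$. They vanish if $v$ is constant. Summing over $i$ defines $\mathcal Cv$.

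The pointwise bounds give (1). Up to an error $o_h(1)\|\nabla\phi\|_2$ from the additions, $\langle\nabla\mathcal Cv,\nabla\phi\rangle=\sum_i\int g_i\cdot\phi$. Poincaré's inequality in each cube then gives (2).

For (3), write $\mathcal Cv=F_1+F_2$, where $F_2$ is the sum of the divergence-free cutoffs of $-v$ at scale $h^3$. Per unit of $\|v\|_{C^1}$, and with $R,L$ fixed, $F_1$ is bounded in $\mathcal V(O^h)$ and small in $L^2$. So $\mathcal S_{O^h}F_1$ is small in $\mathcal Y$, by Lemma 4 and Sobolev interpolation.

The other part satisfies $\|F_2\|_2=O(h^3)$ and $\|F_2\|_5=O(h^{6/5})$. The domains $h^{-3}O^h$ have uniform type. Lemma 4 with $a=h^3$ therefore bounds $\mathcal S_{O^h}F_2$ by $O(h^{3/10})$. ∎

**Lemma 6 (cutoffs).** *Let $\chi(x_3)$ be a cutoff varying on scale $\ell$ in an unperforated part of a pipe. There is an operator $\mathcal T=\chi-\mathcal B$ that preserves the class of divergence-free $H^1$ fields with zero flux and zero wall values. The operator $\mathcal B$ is linear in $\chi'$ and acts within distance $2$ of $\operatorname{supp}\chi'$. The maps*
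$$\mathcal B:L^p\to W^{1,p}\ \ (p=2,3),\qquad\mathcal B,\mathcal B^*:L^2\to L^2\cap L^5$$
*have norm at most $C_R/\ell$. With $\mathcal R=\mathcal B^*-\mathcal B$, and for $z,\phi$ in the above class,*
$$
\langle\mathcal L\mathcal Tz,\phi\rangle=\langle\mathcal Lz,\mathcal T\phi\rangle+\langle\partial_t\mathcal Rz,\phi\rangle+O\big(C_R\ell^{-1}\|z\|_2\|\nabla\phi\|_2\big). \tag{6.1}
$$

*Proof.* Take a partition of unity $\xi_k(x_3)$ subordinate to the intervals $(k-1,k+1)$. Apply Bogovskii's operator on $\omega\times(k-1,k+1)$ to $\xi_k\chi'\phi_3$ minus its mean. The sum over $k$ is $\mathcal B\phi$. The means vanish when $\phi$ has zero flux.

The bounds follow cell by cell. For $\mathcal B^*$, use duality and the embedding $W^{1,5/4}\subset L^2$. In the stated class we also have $\|\mathcal B\phi\|_{H^2}\le C_R\ell^{-1}\|\nabla\phi\|_2$.

The time-derivative part of (6.1) is an identity. In $\langle\nabla\mathcal Tz,\nabla\phi\rangle-\langle\nabla z,\nabla\mathcal T\phi\rangle$, the terms $\chi\nabla z:\nabla\phi$ cancel. In the remaining terms, integrate the derivative off $z$. ∎

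## 7. The flow follows the circuit

### 7.1 An approximate solution

Let currents $q_e\in H^1$, with $q_e(0)=0$, satisfy the current law and $\max Q_k\le B$. Solve (3.1) on each branch. We work in own units.

Let $\psi(\rho)$ be a cutoff equal to $1$ near $0$ and to $0$ for $\rho\ge1$. Let $k_\rho(t)=\rho(4\pi t^3)^{-1/2}e^{-\rho^2/4t}$ be the boundary heat kernel of the half-line. The average $\bar k$ of $\psi k_\rho$ over $\omega$ has $L^1$ norm at most $CR^{-1/2}$. So the equation $g-\bar k*g=q$ has a solution with $\|g-q\|_t\le CR^{-1/2}\|q\|_t$. In each pipe put
$$
U=W(g-\psi\,k_\rho*g)\,e_3+(1-\psi)\big(W(w-q)\,e_3+\lambda V\,e_\theta\big).
$$
This field is divergence-free, vanishes on the wall, and has flux exactly $W|\omega|q$.

Let $a(t)$ be the sum of $\|w-q\|_{C^2}+|V|+R^{1/2}|g-q|$ and the backward maximal function of $g$. Then $|U|\le Ca$, and $\|a\|_t\le CQ_n$ by (3.2).

By (3.1), $\dot V+mV-bw$ has mean zero. So there is a periodic mean-zero function $\Pi(y,t)$ with $\Pi_y=-\lambda^2(\dot V+mV-bw)$. We claim that
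$$
\mathcal LU+U\cdot\nabla U+MU+\nabla\Pi=W\tilde Ge_3+f_0+\operatorname{div}f_1,\qquad\tilde G=G+\partial_t(g-q), \tag{7.1}
$$
with
$$|f_0|+|f_1|\le Ca(1+a)\,(R^{-1/2}+1_{\rho<1}).$$
For $\rho>1$, the axial and angular components are (3.1), up to factors $R/|x'|=1+O(R^{-1/2})$, curvature terms and $W(g-q)Me_3$. For $\rho<1$, use $(\partial_t-\partial_\rho^2)(k_\rho*g)=0$, and write the terms with one derivative of $k_\rho*g$ in divergence form. The other terms there are bounded because $|\partial_t(w-q)|+|\dot V|+|G-\dot q|\le Ca(1+a)$.

Multiply $U$ by a cutoff $\varphi(x_3)$ that vanishes near the ends of the pipe and equals $1$ at distance $1$ from them. In each chamber, together with unit stubs of its pipes, restore the divergence by a Bogovskii field $\mathbf j$. The current law is exactly the condition needed for this. We have $\|\mathbf j\|_{W^{1,4}}\le C_Ra$, with $a$ summed over the adjacent pipes.

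Call the result $v$, and put $v^h=v+\mathcal Cv\in\mathcal V(\Omega_J)$. Then $|v^h|\le Ca$ on pipe pieces, and $|v^h|\le C_Ra$ everywhere. The field
$$u_*=v^h(0)$$
is determined by the battery alone.

By (7.1) and Lemma 5, against test fields in $\mathcal V(\Omega_J)$,
$$
\mathcal Lv^h+\operatorname{div}(v^h\otimes v^h)=\sum_{\rm pipes}W\tilde G\varphi\,e_3+\partial_tF+f. \tag{7.2}
$$
Here $F$ is $\mathbf j+\mathcal Cv$ minus $e^{-t}$ times its initial value, so $F(0)=0$. For test fields supported in stages $n-1,n,n+1$ and normed by $\|\nabla\phi\|_2$,
$$
\|f\|_{L^2_t\mathcal V'}\le CR^{-1/4}\Lambda^{1/2}\hat Q_n,\qquad\text{and}\qquad\|f\|_{L^2_t\mathcal V'}\le C_R\ell^{1/2}\hat Q_n\ \text{ on a junction piece}. \tag{7.3}
$$
Indeed, the wall layers occupy a fraction $O(R^{-1/2})$ of the volume, and (5.2) applies there and in $\mathcal P$. The remaining region, where $MU$ is also an error term, has volume $C_R\ell=o(\Lambda)$. The errors from Lemma 5 are $o_h(1)\hat Q_n$.

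### 7.2 The comparison

For $u_0\in\mathcal V(\Omega)$ put $u_n^\flat=(\mathcal X_{n+1}-\mathcal X_n)(u_0-u_*)$, with $\mathcal X_0=0$. For $n\ge1$ put $\iota_n=C_*\|\nabla u_n^\flat\|_2$, in own units. The large constant $C_*$ is chosen after $\Omega$.

In own units the norm $\|\nabla\cdot\|_2$ is smaller than in physical units. So there is a ball $\mathcal U_1\subset\mathcal V(\Omega)$ centred at $u_*$ on which $C_*\|\nabla u_n^\flat\|_2\le\delta_1$ for all $n\ge0$.

Let $u_0\in\mathcal U_1$, and let $u$ be a strong solution in $\Omega_J$ with datum $u_*+\mathcal X_J(u_0-u_*)$. Since $\Omega_J$ is smooth, $u\in H^1_tL^2_x$. Put
$$u^\flat=\sum_{n<J}e^{-K^nt}u_n^\flat,\qquad\tilde u=u-u^\flat.$$
*Define* $q_e$ by requiring that the flux of $\tilde u$ along the branch $e$ be $W|\omega|q_e$. These currents obey the current law and vanish at $t=0$.

**Proposition 7.** *For suitable $R,L,h,C_*$, independent of $J$ and $u$, these currents satisfy the circuit equations with errors obeying (R).*

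*Proof.* Work on a time interval on which $\max Q_k\le B$. The field $z=\tilde u-v^h$ has zero flux through every pipe, and $z(0)=0$. Let $Z_n$ be its $\mathcal Z$-norm on stage $n$. We assume
$$\max_kZ_k\le L^{5/8} \tag{7.4}$$
and improve this below. By continuity, it then holds throughout.

The terms $\mathcal Lu^\flat+\operatorname{div}(u^\flat\otimes u+\tilde u\otimes u^\flat)$ have $L^2_tH^{-1}$ norm at most $\hat Q_n$ on stage $n$, if $C_*$ is large. Here we use $\|u^\flat\otimes z\|_{L^2}\le\|u^\flat\|_{L^5}\|z\|_{L^{10/3}}$. We absorb these terms into $f$, and obtain
$$
\mathcal Lz+\operatorname{div}\mathcal N=-\sum W\tilde G\varphi\,e_3-\partial_tF-f,\qquad\mathcal N=z\otimes z+v^h\otimes z+z\otimes v^h. \tag{7.5}
$$
The first term on the right vanishes on test fields of zero flux.

*Step 1: localization.* Take a partition of unity $\chi$ subordinate to the pieces, with transitions at distances between $4\ell$ and $5\ell$ from the pipe ends. The corresponding operators of Lemma 6 satisfy $\sum\mathcal Tz=z$. Write $\epsilon_n$ for quantities of size $C_R\ell^{-1}(\hat Z_n+\hat Q_n)$.

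On each piece we construct a field $E$, with values in $\mathcal V$ and $E(0)=0$, such that $\mathcal LE=\partial_t(\mathcal Rz-F)$ up to an error $\epsilon_n$ in $L^2_t\mathcal V'$.

On a pipe piece, put $E^0=\mathcal S_O\mathcal Rz$. Lemmas 4 and 6 give $\|E^0\|_{\mathcal Y}\le\epsilon_n$. Near $\mathcal P$, the curl of $E^0$ solves the heat equation with zero initial value. Interior estimates for the heat equation and the div–curl system give there
$$\|E^0(t)\|_{C^1}\le C\big(\|E^0(t)\|_2+\|E^0\|_{L^2(t-1,t;L^2)}\big).$$
The same estimate applies to $\partial_tE^0$, which justifies differentiating $\mathcal CE^0$ in time. By Lemma 5, for small $h$ the field
$$E=E^0+\mathcal CE^0-\mathcal S_{O^h}(\mathcal CE^0+F)$$
has the required property, and $\|E\|_{\mathcal Y}\le\epsilon_n$. On pipe pieces we set $E'=0$.

On a junction piece $O$, let $\mathcal T'$ be a second cutoff, equal to the identity on the chamber, with transition between $\ell$ and $2\ell$. Put
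$$E'=-\mathcal T'\mathcal S_OF,\qquad E=E'+\mathcal S_O(\mathcal Rz+\mathcal R'\mathcal S_OF).$$
The required property follows from (6.1). We have $\|E'\|_{\mathcal Y}\le C_R\hat Q_n$ and $\|E-E'\|_{\mathcal Y}\le\epsilon_n$. The support of $E'$ meets no pipe piece.

In both cases, (6.1) and (7.5) show that $\zeta=\mathcal Tz-E$ satisfies $\zeta(0)=0$ and
$$
\langle\mathcal L\zeta,\phi\rangle=\langle\mathcal N,\nabla\mathcal T\phi\rangle+\langle f',\phi\rangle \tag{7.6}
$$
for all $\phi$ in $\mathcal V$ of the piece. Here $f'$ obeys (7.3) with $\epsilon_n$ added.

*Step 2: the energy estimate.* Take $\phi=\zeta$ in (7.6). Note that $\|\zeta\|_{\mathcal Z}\le C_R\|\zeta\|_{\mathcal E}$.

The map $\zeta\mapsto\nabla\mathcal T\zeta-\chi\nabla\zeta$ has norm at most $C_R/\ell$ on $L^2$ and on $L^3$. Also $\mathcal Z\subset L^3_{t,x}$, and $\|az\|_{L^2_{t,x}}\le\|a\|_{L^{10/3}}\|z\|_{L^5_tL^2_x}$. So after time integration this part contributes at most $\epsilon_n(1+\hat Z_n)\|\zeta\|_{\mathcal E}$.

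In the main part $\langle\chi\mathcal N,\nabla\zeta\rangle$, substitute $\chi z=\zeta+E'+E''$. Here $E''=E-E'+\mathcal Bz$ has $\mathcal Y$-norm at most $\epsilon_n$. Four kinds of terms arise.

- The term $\int(z\cdot\nabla\zeta)\cdot\zeta$ vanishes.
- The terms containing $E''$ contribute at most $\epsilon_n(1+\hat Z_n)\|\zeta\|_{\mathcal E}$, by Hölder's inequality with exponents $\frac{10}3,5,2$.
- The terms containing $v^h$ and $\zeta$ are bounded at each time by $2\|v^h\|_\infty\|\zeta\|_2\|\nabla\zeta\|_2$.
- On the support of $E'$ we have $z=\zeta+E$. So the terms containing $E'$ give $C\|E'\|_5\|\zeta\|_2^{2/5}\|\nabla\zeta\|_2^{8/5}$, plus a source of size $C_R\hat Q_n$ in $L^2_t\mathcal V'$.

Now apply Young's and Gronwall's inequalities. The Gronwall exponent is $C\int(\|v^h\|_\infty^2+\|E'\|_5^5)\,dt$. On junction pieces it is at most $C_R$. On pipe pieces it is at most $C$, *independently of $R$*. Hence $\|\zeta\|_{\mathcal E}$ is bounded by the appropriate right side of (7.3), plus $\epsilon_n(1+\hat Z_n)$.

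Since $z=\sum(\zeta+E)$, (7.4) gives $\hat Z_n\le C_RL^{1/2}\hat Q_n+C_RL^{-1/8}\hat Z_n$. For large $L$ it follows that
$$\hat Z_n\le C_RL^{1/2}\hat Q_n, \tag{7.7}$$
which improves (7.4).

Let $\zeta^p$ and $\zeta^j$ be the sums of the fields $\zeta$ over pipe pieces and over junction pieces. Let $E$ and $E'$ now also denote sums over pieces. On stages $n-1$ and $n$ we have $z=\zeta^p+\zeta^j+E$, with
$$
\begin{gathered}
\|\zeta^p\|_{\mathcal E}\le CR^{-1/4}\Lambda^{1/2}\hat Q_n,\qquad\|\zeta^j\|_{\mathcal E}\le C_R\ell^{1/2}\hat Q_n,\\
\|E'\|_{\mathcal Y}\le C_R\hat Q_n,\qquad\|E-E'\|_{\mathcal Y}\le C_RL^{-1/4}\hat Q_n .
\end{gathered}\tag{7.8}
$$

*Step 3: the voltage law.* Choose a spanning tree containing three arms of each bridge. Each fundamental cycle then lies in two consecutive stages, say $n-1$ and $n$. Fix such a cycle and use the units of stage $n$.

Let $\Phi$ be a smooth divergence-free field carrying flux $|\omega|$ around the cycle and vanishing near the walls. In the pipes, take it to be a multiple of $(1-\psi)e_3$. Put $\Phi^h=\Phi+\mathcal C\Phi$. This field is bounded by $C$ on pipe pieces and by $C_R$ everywhere. By Lemma 5, for $\phi\in\mathcal V(\Omega_J)$,
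$$\|\Phi^h\|_{H^1}\le C\Lambda^{1/2},\qquad|\langle\nabla\phi,\nabla\Phi^h\rangle|\le C\Lambda^{1/2}\|\phi\|_2,$$
where the last norm is taken over the two stages.

Testing (7.5) with $\Phi^h$ gives
$$
W\Lambda\sum_{e\in\rm cycle}\pm\,l_e'\tilde G_e=\partial_tr^{(1)}+r^{(2)}.
$$
Here the voltages are converted to the units of stage $n$, $\ l_e'=l_e+O(C_R/L)$, and
$$r^{(1)}=-\langle z+F,\Phi^h\rangle,\qquad r^{(2)}=\langle\mathcal N-\nabla z,\nabla\Phi^h\rangle-\langle f,\Phi^h\rangle.$$
We claim that
$$\|r^{(1)}\|_t+\|r^{(2)}\|_{L^2}\le CR^{-1/4}\Lambda\hat Q_n. \tag{7.9}$$
Terms of size $C_R(\ell L)^{1/2}\hat Q_n$ are acceptable, since $\ell=o(L)$.

The linear terms are bounded by (7.3), (7.8) and the two estimates for $\Phi^h$. For the $L^2_t$ norm of $\langle\zeta^p,\Phi^h\rangle$, use (5.2), and use the Poincaré constant $C_R$ only on the remaining volume $C_R\ell$.

In products of two fields from $\{\zeta^p,\zeta^j\}$, move the derivative off $\Phi^h$ and use $\|\zeta\cdot\nabla\zeta'\|_{L^2_tL^1_x}\le\|\zeta\|_{\mathcal E}\|\zeta'\|_{\mathcal E}$. The product of $\zeta^p$ with itself gives $CR^{-1/2}\Lambda\hat Q_n$, and the others are acceptable.

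Estimate all other products in $L^2_{t,x}$. The product of $v^h$ and $\zeta^p$ is at most $C\|a\|_{L^2}\|\zeta^p\|_{\mathcal E}$. The rest are at most $C_R\ell^{1/2}\hat Q_n$, because $E'$ and $\zeta^p$ have disjoint supports. This proves (7.9).

Replacing $\tilde G_e$ by $G_e$, and $l_e'$ by $l_e$, produces terms of the same form and size. Since $r^{(1)}(0)=0$,
$$\partial_tr^{(1)}+r^{(2)}=(\partial_t+1)\big(r^{(1)}+e^{-t}*(r^{(2)}-r^{(1)})\big).$$
Assign the resulting error to the one branch of the cycle outside the tree, and give the tree branches zero error. Then the voltage law holds, with $\|r_e\|_t\le CR^{-1/4}\hat Q_n$. Choose $R$ so that $CR^{-1/4}\le\delta_1$, and then choose $L$, $h$ and $C_*$ in this order. ∎

## 8. Proof of the Theorem

**Blow-up for data in $\mathcal U_1$.** Let $u_0\in\mathcal U_1$, and suppose that its strong solution $u$ in $\Omega$ exists on $[0,T_1]$. We show that $T_1\le2/K$.

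Let $u_J$ be Leray–Hopf solutions in $\Omega_J$ with data $u_*+\mathcal X_J(u_0-u_*)$. These data converge to $u_0$ in $\mathcal V$. By the usual compactness argument, a subsequence converges to a weak solution in $\Omega$ satisfying the energy inequality from time $0$. By (F2), this limit is $u$.

The energy equality for $u$ forces $\nabla u_J\to\nabla u$ in $L^2_{t,x}$. Along a further subsequence, $u_J(t)\to u(t)$ in $\mathcal V$ for almost every $t$. Apply (F1) and (F2) from a sufficiently fine finite set of such times, including $0$. For large $J$, the $u_J$ are then strong on $[0,T_1]$ and bounded in $L^\infty_t\mathcal V$ uniformly in $J$.

Propositions 7 and 3 apply to each $u_J$. Put $T=\min(T_1,\tau_J)$. If $\tau_n\le T$, then $q_n\ge1$ at some time. The flux of $u^\flat$ is negligible, so Poincaré's inequality and scaling give, at that time,
$$\|\nabla u_J\|_2^2\ge cK^{n/2}.$$
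Hence there is $j$, independent of $J$, with $\tau_j>T$. For $J>j$, Proposition 3(2) gives $\tau_J>T$. Thus $T_1=T\le2/K$.

The maximal existence time therefore satisfies $T^*\le2/K$. By (F1), $\|\nabla u(t)\|_2\ge c(T^*-t)^{-1/4}$.

**Proof of (a).** Let $u'$ be the strong solution with datum $u_*$. Choose $t_1<\frac12$ so that on $[0,t_1]$ it stays in the ball concentric with $\mathcal U_1$ of half the radius.

Let $u$ be any Leray–Hopf solution with $\|u(0)-u_*\|_2$ small. By (F2), $\int_0^{t_1}\|\nabla(u-u')\|_2^2\,dt$ is small. So there is $s\in(0,t_1)$ such that $u(s)\in\mathcal U_1$ and the energy inequality holds from $s$. From then on, $u$ coincides with the strong solution starting at $u(s)$, which blows up by time $s+2/K<1$. This proves the first assertion, with $\mathcal U$ a small ball about $u_*$.

A global Fujita–Kato solution would be a Leray–Hopf solution that is strong for all $t>0$. So none exists.

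**Proof of (b).** By density, choose $u_0\in C^\infty_{c,\sigma}(\Omega)\cap\mathcal U\cap\mathcal U_1$. Time analyticity and local regularity for the stationary Stokes system give smoothness on $(\overline\Omega\setminus\{0\})\times(0,T^*)$.

The energy estimate for $u-u_0$ gives $\|u(t)-u_0\|_2\le Ct$ for small $t$. Applying (F2) to time translates then bounds $\|\partial_tu\|_2$ on $[0,T_1]$, for every $T_1<T^*$.

Fix such a $T_1$; constants may now depend on $\Omega$, $u_0$ and $T_1$. We have $\iota_n=0$ for large $n$. Proposition 3(3) and (7.7) give, after letting $J\to\infty$,
$$\|u\|_{L^2_{t,x}(\text{stage }n)}\le CK^{-6n}$$
in own units. In these units $\|\partial_tu\|_2$ and $\|\nabla u\|_2$ are bounded uniformly in $n$. By local stationary regularity, so is $\|u\|_{H^2(\text{stage }n)}$.

Interpolation in time gives $\|u(t)\|_{L^2(\text{stage }n)}\le CK^{-4n}$. Interpolation in space then gives $\|u(t)\|_{L^\infty(\text{stage }n)}\le CK^{-n}$. In physical units this says that $|u(x,t)|\le C|x|$ on $\Omega\times[0,T_1]$.

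Finally, the energy estimate for time differences gives
$$\|\partial_tu(t)\|_2\le C\exp\Big(C\int_0^t\|u\|_\infty^2\,ds\Big),$$
with $C$ independent of $t<T^*$. Moreover $\|\nabla u\|_2^2=-\langle\partial_tu,u\rangle$. If $\int_0^{T^*}\|u\|_\infty^2\,dt$ were finite, $\|\nabla u\|_2$ would stay bounded up to $T^*$, which is impossible. ∎
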